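\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\usepackage{indentfirst}
\hypersetup{colorlinks=true,urlcolor=blue,linkcolor=magenta,citecolor=blue}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathop{\mathbf{E}}}
\newcommand{\DT}{\mathsf{DT}}
\newcommand{\GIP}{\mathsf{GIP}}
\newcommand{\disc}{\mathsf{disc}}
\newcommand{\dir}{\mathsf{dir}}
\newcommand{\wt}{\mathsf{wt}}
\newcommand{\Low}{\mathsf{Low}}
\newcommand{\spn}{\mathsf{span}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calO}{\mathcal{O}}
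\newcommand{\calX}{\mathcal{X}}
\newcommand{\calY}{\mathcal{Y}}
\newcommand{\calW}{\mathcal{W}}

\title{Lifting with a Constant-Size Gadget for Three Players}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a lossless query-to-communication lifting theorem with a gadget of constant size, for three players in the number-in-hand model. There is an explicit gadget $g$, with $26$ input bits per player, such that for every $n$ and every function or search problem $S$ on $n$ bits,
\[ \DT(S) - 2 \leq D(S\circ g) \leq O(\DT(S)). \]
Here $\DT$ is decision tree depth and $D$ is deterministic communication complexity, with no restriction on the messages. The lower bound extends to every gadget whose three-party discrepancy is below an absolute constant. For the generalized inner product on $t$ bits we obtain the tight bound $\Theta(t\cdot \DT(S))$ as soon as $t$ exceeds an absolute constant. The proof is a short argument in linear algebra. For two players it gives a gadget with $O(1+\log(n/\DT(S)))$ bits; it does not settle the general two-player question.
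\end{abstract}

\section{Introduction}
Can one fixed gadget turn every lower bound for decision trees into an equally strong lower bound for communication? Let $S\subseteq\{0,1\}^n\times\calO$ be a search problem, such as a total or partial Boolean function. Let $g$ be a Boolean function whose input is divided among several players. In the problem $S\circ g$, the players receive $n$ inputs to $g$ and must solve $S$ on the string of the $n$ values of $g$. They can always follow a decision tree for $S$, so
\begin{align}\label{eq:upper}
D(S\circ g)\leq \DT(S)\cdot D(g),
\end{align}
where $\DT$ denotes decision tree depth and $D$ denotes deterministic communication complexity. A \emph{lifting theorem} asserts that \eqref{eq:upper} is tight up to a constant factor. In the known lifting theorems for general protocols the gadget grows with $n$, and removing this dependence is a central problem of the area \cite{GLMWZ,LMMPZ,BK,MM}.

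We remove it when there are three or more players. Throughout, each player sees only their own input (the number-in-hand model), and all messages are public. We first describe what was known.

\subparagraph*{Lifting with Large Gadgets.}
Raz and McKenzie \cite{RM} (see also \cite{GPW}) proved a two-player lifting theorem for the index gadget with $n^{O(1)}$ positions. The number of positions was later reduced \cite{LMMPZ,dRV}, and the theorem was extended to the inner product on $\Theta(\log n)$ bits \cite{CKLM,WYY}. Building on \cite{CFKMP}, Manor and Meir handled all gadgets of polynomially small discrepancy.

\begin{theorem}[\cite{MM}]
There is a constant $c$ such that if a two-player gadget $g$ has discrepancy $2^{-\Delta}$ under the uniform distribution and $\Delta\geq c\log n$, then $D(S\circ g)=\Omega(\DT(S)\cdot\Delta)$ for every search problem $S$ on $n$ bits.
\end{theorem}

These proofs maintain large, well-spread sets of inputs and show that the gadgets can still take all possible values on them. Beame and Koroth \cite{BK} showed that this property fails for small index and inner product gadgets, even on sets of density $1/2$. Their example only needs an input with which one player forces the value of the gadget, so it persists when there are more players.

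\subparagraph*{Lifting with Small Gadgets.}
For gadgets of constant size, earlier results make one of two concessions. The first is to lift a weaker measure, such as degree or approximate degree \cite{Sherstov}, critical block sensitivity \cite{HN,GP}, or Nullstellensatz degree \cite{dRMNPRV}. Iyer \cite{Iyer} lifted sensitivity with an arbitrary gadget, and deduced the following.

\begin{theorem}[\cite{Iyer}]
If $g$ is a two-player gadget and $D(g)$ exceeds an absolute constant, then $D(f\circ g)=\Omega\big(\DT(f)^{1/6}\cdot\sqrt{D(g)}\big)$ for every $f:\{0,1\}^n\to\{0,1\}$.
\end{theorem}

He suggested that the right bound is $\Omega(\DT(f)\cdot D(g))$ whenever $g$ is complex enough. The second concession is to restrict the messages. Constant-size gadgets lift decision trees to parity decision trees \cite{CMSS,BK}, and to protocols in which one of the two players sends only parities \cite{BK,PS}.

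With a third player, neither concession is needed.

\begin{theorem}[Main Theorem]\label{thm:main}
For every integer $b\geq 6$ there is an explicit three-player gadget $g_b$, with $4b+2$ input bits per player, such that the following holds for every $n$ and every search problem $S$ on $n$ bits. Every deterministic protocol for $S\circ g_b$ has at least $\frac14\cdot 2^{(b-3)\DT(S)/3}$ leaves. In particular,
\[ D(S\circ g_b)\geq \frac{b-3}{3}\cdot\DT(S)-2 \qquad\text{and}\qquad D(S\circ g_6)\geq \DT(S)-2. \]
\end{theorem}

To our knowledge, this is the first theorem that lifts decision tree depth to unrestricted protocols with a constant-size gadget, a constant number of players and a constant-factor loss. It also has a two-player reading. Give Bob the inputs of two of the players. Then the lower bound holds against protocols in which Alice is unrestricted and each message of Bob is an arbitrary function of one of his two halves. A parity of Bob's bits takes two such messages, so this class contains the protocols of \cite{BK}, up to a factor of two in cost.

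\subparagraph*{Other Gadgets.}
Since $g_6$ is a fixed finite function, it appears inside many other gadgets. The generalized inner product is $\GIP_t(x,y,w)=\bigoplus_{i=1}^t x_iy_iw_i$.

\begin{corollary}\label{cor:gip}
There is a constant $t_0$ such that for all $t\geq t_0$, all $n$ and every search problem $S$ on $n$ bits,
\[ D(S\circ\GIP_t)=\Theta(t\cdot \DT(S))=\Theta(\DT(S)\cdot D(\GIP_t)). \]
The same holds for the generalized inner product of any fixed larger number of players.
\end{corollary}

Thus the three-player analogue of the bound suggested in \cite{Iyer} holds for $\GIP_t$, with no relation between $t$ and $n$. For a general gadget $g:\calX\times\calY\times\calW\to\{0,1\}$, define
\[ \disc(g):=\max_{\varphi_0,\varphi_1,\varphi_2}\Big|\E_{x,y,w}\big[(-1)^{g(x,y,w)}\varphi_0(y,w)\varphi_1(x,w)\varphi_2(x,y)\big]\Big|, \]
where $x,y,w$ are uniform and the $\varphi_j$ take values in $\{-1,1\}$. Up to a constant factor, this is the discrepancy over cylinder intersections of Babai, Nisan and Szegedy \cite{BNS}.

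\begin{corollary}\label{cor:disc}
There is a constant $\varepsilon_0>0$ such that every three-player gadget $g$ with $\disc(g)<\varepsilon_0$ satisfies $D(S\circ g)\geq\DT(S)-2$, for all $n$ and every search problem $S$ on $n$ bits.
\end{corollary}

For two unrestricted players, the method needs a gadget whose size depends on the ratio $n/\DT(S)$. We record this as a by-product.

\begin{theorem}\label{thm:two}
For every integer $b\geq 8$ there is an explicit two-player gadget $g'_b$, with $4b+2$ input bits per player, such that the following holds. If $S$ is a search problem on $n$ bits with $\DT(S)\geq1$ and $b\geq 2\log(n/\DT(S))+8$, then $D(S\circ g'_b)\geq b\cdot\DT(S)/8-2$.
\end{theorem}

\subparagraph*{Other Related Work.}
Additional players have helped with lifting before: Yao \cite{Yao} related the four-player complexity of XOR functions to parity decision trees, up to a polynomial. Recently, Pabbaraju \cite{Pabbaraju} used a constant-size gadget to lift a particular family of unambiguous DNFs.

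\subparagraph*{Techniques.}
The proof rests on a lemma of linear algebra. Let $\calB$ be a finite collection of real functions on a finite set, with a strict partial order $\prec$. For $u\in\calB$, put $\Low(u):=\spn\{u'\in\calB: u'\prec u\}$. We write $u|_X$ for the restriction of $u$ to a set $X$.

\begin{definition}\label{def:stable}
A family $(u_a)_{a\in I}$ of members of $\calB$ is \emph{stable on $X$} if $I$ can be ordered so that, for every $a$, the function $u_a|_X$ is not the restriction to $X$ of any function in
\[ E_a:=\spn\{u_{a'}:a'<a\}+\sum_{a'\leq a}\Low(u_{a'}). \]
\end{definition}

\begin{lemma}\label{lem:split}
Let $X=X_0\cup X_1$, and let $(u_a)_{a\in I}$ be members of $\calB$ whose restrictions to $X$ are linearly independent. Then there are a partition $I=I_0\cup I_1$ and members $u'_a\preceq u_a$ of $\calB$ such that $(u'_a)_{a\in I_0}$ is stable on $X_0$ and $(u'_a)_{a\in I_1}$ is stable on $X_1$.
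\end{lemma}

We use the lemma to carry out exponentially many simulations of a protocol together. In each simulation, each player holds the indicator of a product set. Initially every factor is a \emph{point} or a \emph{line} of a finite plane, and moving down in $\prec$ turns points into lines through them. A player whose function is stable can exchange a point for a punctured line through it, because the sum of the two is a line. The gadget is designed so that the direction of the punctured line determines its value. In this way, a player who holds a point controls that coordinate.

Each coordinate starts with two players holding a point. When a bit is sent, Lemma~\ref{lem:split} distributes the simulations between the two children. It may turn some of the speaker's points into lines. We query these coordinates, and in each of them the other player who holds a point enforces the answer. That player is not speaking, so their control is intact. Consequently, every query creates one new line.

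It remains to see that few lines are created. The third player in each coordinate starts with a line, so every player starts with lines in a third of the coordinates. The plane has far fewer lines than points. Beyond this starting level, each additional line therefore confines a function to a space whose dimension is smaller by a constant factor. The functions stay linearly independent, and one bit of communication can at most double the room available to them. So a typical simulation gains only $O(1)$ lines per bit.

Several ingredients have precedents. Letting the listener set the value of a gadget is standard in lifting \cite{GPWrand}, and giving each coordinate a random owner is familiar from information complexity \cite{BJKS}. Row reduction is central to \cite{BK,CMSS}, where the messages themselves are linear. The shortest-cycle exchange in the proof of Lemma~\ref{lem:split} is a classical device of matroid theory \cite{Krogdahl}. The dimension count is in the spirit of Hilbert function arguments such as \cite{NW}.

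\subparagraph*{Organization.}
Section~\ref{sec:prelim} fixes notation. Lemma~\ref{lem:split} is proved in Section~\ref{sec:lemma}. Section~\ref{sec:main} contains the proof of Theorem~\ref{thm:main}, followed by those of the corollaries and of Theorem~\ref{thm:two}.

\section{Preliminaries}\label{sec:prelim}
Logarithms are to base $2$, and vector spaces are over the reals. We identify a set with its indicator function. A search problem is a relation $S\subseteq\{0,1\}^n\times\calO$ in which every input has at least one valid output. A partial function is viewed as a search problem by allowing every output outside its domain.

The three players are numbered by $\Z_3=\{0,1,2\}$. A \emph{protocol} is a binary tree whose leaves are labeled by outputs. Each internal node belongs to one player, the \emph{speaker}, who chooses a child as a function of their own input. The cost is the depth of the tree. The following is immediate by induction.

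\begin{fact}\label{fact:product}
The inputs that reach a node $v$ form a product set $X^0_v\times X^1_v\times X^2_v$. If player $j$ speaks at $v$ and the children are $v_0,v_1$, then $X^j_v=X^j_{v_0}\cup X^j_{v_1}$, and the sets of the other players are the same at $v$, $v_0$ and $v_1$.
\end{fact}

For a partial assignment $\rho$, let $|\rho|$ be the number of assigned variables. Let $\DT(S|\rho)$ be the least depth of a decision tree that solves $S$ on all extensions of $\rho$. It is zero exactly when some output is valid for all extensions. Since a tree may begin by querying any variable, we have the following.

\begin{fact}\label{fact:adversary}
If $\rho$ leaves $z_i$ unassigned, then for some $c\in\{0,1\}$ the extension $\rho'$ of $\rho$ by $z_i=c$ satisfies $\DT(S|\rho')\geq\DT(S|\rho)-1$.
\end{fact}

Write $S\circ\oplus_m$ for the problem in which each variable of $S$ is replaced by the parity of a block of $m$ new variables. An adversary can answer arbitrarily until the last variable of a block is queried, and then choose the parity by Fact~\ref{fact:adversary}. This forces $\DT(S)$ blocks to be read completely.

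\begin{fact}\label{fact:xor}
$\DT(S\circ\oplus_m)=m\cdot\DT(S)$.
\end{fact}

A gadget $h$ \emph{embeds} in a gadget $g$ if there are maps $\alpha,\beta,\gamma$ with $h(x,y,w)=g(\alpha(x),\beta(y),\gamma(w))$ for all $x,y,w$. In that case $D(S\circ h)\leq D(S\circ g)$ for every $S$.

Finally, two properties of stability follow directly from Definition~\ref{def:stable}.

\begin{fact}\label{fact:stable}
Suppose that a family is stable on $X$. Then so is every subfamily. Moreover, the restrictions of its members to $X$ are linearly independent, and in particular nonzero.
\end{fact}

\section{Proof of Lemma~\ref{lem:split}}\label{sec:lemma}
We first find the partition. The vectors $(u_a|_{X_0},u_a|_{X_1})\in\mathbb{R}^{X_0}\oplus\mathbb{R}^{X_1}$ are linearly independent, and
\[ (u_a|_{X_0},u_a|_{X_1})=(u_a|_{X_0},0)+(0,u_a|_{X_1}). \]
If a member of an independent family is a sum of two vectors, then one of the two lies outside the span of the other members, and so can replace it. Make such a replacement for each $a$ in turn. This gives a partition $I=I_0\cup I_1$ such that $(u_a|_{X_c})_{a\in I_c}$ is independent for both $c\in\{0,1\}$.

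Fix $c$. Among all choices of $u'_a\preceq u_a$ for $a\in I_c$ whose restrictions to $X_c$ are independent, take one that minimizes
\begin{align}\label{eq:potential}
\sum_{a\in I_c}|\{u\in\calB:u\prec u'_a\}|.
\end{align}
Write $f_a:=u'_a|_{X_c}$. If $u\prec u'_a$, then $u|_{X_c}$ lies in the span of $(f_{a'})_{a'\in I_c}$. Otherwise, replacing $u'_a$ by $u$ would preserve independence and decrease \eqref{eq:potential}. Hence $u|_{X_c}$ has a unique expansion in the $f_{a'}$.

Define a directed graph on $I_c$, with loops allowed. It has an arc $a\to a'$ if, for some $u\prec u'_a$, the coefficient of $f_{a'}$ in $u|_{X_c}$ is nonzero.

\begin{claim}
The graph has no directed cycle, and in particular no loop.
\end{claim}
\begin{proof}
Suppose that $a_1\to a_2\to\cdots\to a_m\to a_1$ is a shortest cycle, with $m\geq1$ and indices taken modulo $m$. There is no other arc among these vertices, since it would close a shorter cycle. For each $i$, let $h_i\prec u'_{a_i}$ witness the arc $a_i\to a_{i+1}$. Then
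\[ h_i|_{X_c}\in \lambda_i f_{a_{i+1}}+\spn\{f_a: a\notin\{a_1,\ldots,a_m\}\}\qquad\text{for some }\lambda_i\neq0. \]
Replace $u'_{a_i}$ by $h_i$ for all $i$ simultaneously. The new restrictions span the same space as the old ones and are equally many, so they are independent. But \eqref{eq:potential} has decreased, a contradiction.
\end{proof}

Order $I_c$ so that every arc points to a smaller index. For $a'\leq a$, every function in $\Low(u'_{a'})$ then restricts to a combination of the $f_{a''}$ with $a''<a$. The same is therefore true of every function in $E_a$. Since $f_a$ is not such a combination, the family is stable on $X_c$. \qed

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

\subparagraph*{The Gadget.}
Let $q=2^b$. Choose four distinct directions in the plane $\F_q^2$, and name them by the pairs $e=(e_1,e_2)\in\{0,1\}^2$. Let $\calL$ be the set of the $4q$ lines with these directions, and let $\ell(p,e)$ be the line through $p$ with direction $e$. Let $\Omega$ be the disjoint union of $\F_q^2$ and $\calL$. For $\ell\in\calL$, let $\bar\ell\subseteq\Omega$ consist of the $q$ points of $\ell$ together with the element $\ell$ itself. This extra element only serves to make points and lines linearly independent. Define the \emph{ray}
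\[ R(p,e):=\bar\ell(p,e)\setminus\{p\}. \]
For each $p$, the four rays $R(p,e)$ are disjoint. For $a\in\Omega$, put $\dir_p(a)=e$ if $a\in R(p,e)$, and $\dir_p(a)=*$ if $a$ lies in none of the four rays. In particular, $\dir_p(p)=*$. Define a symmetric function $H$ on pairs from $\{0,1\}^2\cup\{*\}$ by
\[ H(*,*)=0,\qquad H(e,*)=H(*,e)=e_1,\qquad H(e,e')=e_2\oplus e'_2. \]

Let $\Gamma$ be the abelian group $\Z_3\times\F_q^2$, and let $\Sigma=\Gamma\times\Omega$. Player $j$ receives $(s_j,a_j)\in\Sigma$, and
\[ g_b\big((s_0,a_0),(s_1,a_1),(s_2,a_2)\big):=H\big(\dir_p(a_{k+1}),\dir_p(a_{k+2})\big),\quad\text{where }(k,p)=s_0+s_1+s_2. \]
Thus the $s_j$ jointly select a center $p$ and a \emph{passive} player $k$, whose element $a_k$ is ignored. The other two players are \emph{active}. We have $|\Sigma|=3q^2(q^2+4q)\leq 4q^4$, so an input fits in $4b+2$ bits. Unused bit strings may be read as any fixed element of $\Sigma$.

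Fix $S$, let $d=\DT(S)$, and fix a protocol for $S\circ g_b$ with $L$ leaves. After adding at most two variables that both $S$ and the protocol ignore, we may assume that $n=3r$ for an integer $r$.

\subparagraph*{Boxes.}
A \emph{cell} is a subset of $\Sigma$ of one of three kinds: a \emph{point cell} $\{s\}\times\{p\}$ with $p\in\F_q^2$, a \emph{line cell} $\{s\}\times\bar\ell$, or a \emph{ray cell} $\{s\}\times R(p,e)$. As indicator functions, they satisfy
\begin{align}\label{eq:ray}
\{s\}\times R(p,e)=\{s\}\times\bar\ell(p,e)\;-\;\{s\}\times\{p\}.
\end{align}
A \emph{box} is a product $U=U_1\times\cdots\times U_n\subseteq\Sigma^n$ of cells. Its \emph{weight} $\wt(U)$ is the number of its line cells. We let $\calB$ be the set of boxes, and write $U'\prec U$ if $U'$ arises from $U$ by replacing one or more point cells by line cells that contain them. This is a strict partial order.

\begin{claim}\label{claim:ray}
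Let $(U_a)_{a\in I}$ be a family of boxes that is stable on $X$. For each $a$, obtain $\widetilde U_a$ from $U_a$ by replacing any number of point cells $\{s\}\times\{p\}$ by ray cells $\{s\}\times R(p,e)$, with arbitrary directions. Then $(\widetilde U_a)_{a\in I}$ is stable on $X$.
\end{claim}
\begin{proof}
Expanding the new ray cells by \eqref{eq:ray} gives $\widetilde U_a\in\pm U_a+\Low(U_a)$. If $W\prec\widetilde U_a$, then $W$ has the same new ray cells, and expanding them writes $W$ as a signed sum of boxes $\prec U_a$. So $\Low(\widetilde U_a)\subseteq\Low(U_a)$. Keep the order on $I$. The space $\widetilde E_a$ of the new family is contained in $E_a$, and $\widetilde U_a\in\pm U_a+E_a$. If $\widetilde U_a$ agreed on $X$ with a function in $\widetilde E_a$, then $U_a$ would agree on $X$ with a function in $E_a$.
\end{proof}

Call a box \emph{basic} if it has no ray cell. The point cells and line cells are linearly independent, since the element $(s,\ell)$ lies in only one of them and the point cells are distinct singletons. Taking tensor products, the basic boxes are linearly independent. The number of basic boxes of weight $w$ is
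\begin{align}\label{eq:count}
N_w=|\Gamma|^n\binom{n}{w}(4q)^w(q^2)^{n-w},\qquad\text{so that}\qquad \frac{N_{w+1}}{N_w}=\frac{n-w}{w+1}\cdot\frac4q.
\end{align}
Let $V_w$ be the span of the basic boxes of weight at least $w$. By \eqref{eq:ray}, every box of weight at least $w$ lies in $V_w$. For $w\geq r$ the ratio in \eqref{eq:count} is at most $8/q\leq1/8$. Hence, for every integer $t\geq0$,
\begin{align}\label{eq:dim}
\dim V_{r+t}\leq\frac87\cdot\Big(\frac8q\Big)^t\cdot N_r.
\end{align}

\subparagraph*{Runs and Teams.}
Consider a triple of boxes $(U^0,U^1,U^2)$, one for each player, and a coordinate $i$. Write $U^j_i=\{s_j\}\times A_j$ and $(k,p)=s_0+s_1+s_2$. Suppose that the passive player $k$ has a line cell. We say that coordinate $i$ is
\begin{itemize}
\item \emph{free} if $A_{k+1}=A_{k+2}=\{p\}$;
\item \emph{fixed to} $c\in\{0,1\}$ if, for some direction $e$, one of $A_{k+1},A_{k+2}$ is $\bar\ell(p,e)$ and the other is $R(p,e')$, where $e'=(c,c\oplus e_2)$.
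\end{itemize}
In the second case $g_b$ equals $c$ on all of $U^0_i\times U^1_i\times U^2_i$. Indeed, $\dir_p$ takes only the values $*$ and $e$ on $\bar\ell(p,e)$, and $H(*,e')=H(e,e')=c$.

We create one \emph{run} for every triple in which all coordinates are free and each player is passive in exactly $r$ coordinates. A run is a token that will travel from the root of the protocol to a leaf. It carries a triple of boxes, which changes along the way.

Initially, the box of player $j$ in any run is basic of weight $r$. Each such box belongs to player $j$ in the same number of runs, namely
\[ \binom{2r}{r}\cdot(q^2)^r\cdot(4q)^{2r}\cdot|\Gamma|^n. \]
The four factors count the choices of the passive players in the $2r$ coordinates where $j$ is active, the centers in the $r$ coordinates where $j$ is passive, the lines of the other players, and their group elements. So we can partition the runs into \emph{$j$-teams} of size $N_r$, such that within a team every basic box of weight $r$ occurs exactly once as the initial box of player $j$. Fix such a partition for each $j$. The three partitions need not be related, and they never change.

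\subparagraph*{The Simulation.}
We now send the runs down the protocol tree.

\begin{claim}\label{claim:simulation}
The runs can be moved from the root to the leaves, and their boxes updated, so that the following hold on arrival at every node $v$.
\begin{enumerate}[(i)]
\item In each run that reaches $v$, every coordinate is free or fixed. The partial assignment $\rho$ given by the fixed coordinates satisfies $\DT(S|\rho)\geq d-|\rho|$.
\item For every player $j$ and every $j$-team, the boxes of player $j$ in the runs of this team that reach $v$ form a family that is stable on $X^j_v$.
\end{enumerate}
\end{claim}
\begin{proof}
At the root, (i) holds with $\rho$ empty. For (ii), note that $X^j_v=\Sigma^n$, that $\Low(U)\subseteq V_{r+1}$ for every box $U$ of weight $r$, and that the basic boxes of weight $r$ are linearly independent modulo $V_{r+1}$.

Suppose that (i) and (ii) hold at a node $v$ with speaker $j$ and children $v_0,v_1$. For each $j$-team, apply Lemma~\ref{lem:split} to the family in (ii) and to $X^j_v=X^j_{v_0}\cup X^j_{v_1}$. Every run at $v$ lies in exactly one $j$-team, so this assigns it a child and a new box for player $j$. Condition (ii) then holds for player $j$ at both children, and we make no further change to that player's boxes in this step.

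Now take one run, and go through the coordinates in which its cell for player $j$ has just changed. Point cells occur only in free coordinates. So each of these coordinates was free, player $j$ is active in it, and the set $\{p\}$ of player $j$ has become $\bar\ell(p,e)$ for some $e$. Choose a value $c$ for the coordinate by Fact~\ref{fact:adversary}, applied to the current $\rho$ of this run. Replace the set $\{p\}$ of the \emph{other} active player by $R(p,(c,c\oplus e_2))$. The coordinate is now fixed to $c$. Once all these coordinates have been treated, (i) holds.

Finally, let $j'\neq j$ and consider a $j'$-team. In its runs at $v$, the boxes of player $j'$ have changed only as in Claim~\ref{claim:ray}, so they are still stable on $X^{j'}_v$. This set is the same at both children, and the runs that go to either child give a subfamily. By Fact~\ref{fact:stable}, (ii) holds for $j'$.
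\end{proof}

\begin{claim}\label{claim:leaf}
Every run ends with at least $d$ fixed coordinates.
\end{claim}
\begin{proof}
Suppose that the run ends at the leaf $v$ with partial assignment $\rho$, and let $z\in\{0,1\}^n$ be any extension of $\rho$. In each free coordinate $i$, replace the set $\{p\}$ of one active player by $R(p,(z_i,0))$. Since $H((z_i,0),*)=z_i$, the gadget now equals $z_i$ on the product of the three cells. The same already holds in the fixed coordinates.

By Claim~\ref{claim:ray} and Fact~\ref{fact:stable}, the resulting box of each player $j$ is nonzero on $X^j_v$, so it contains some $x^j\in X^j_v$. The input $(x^0,x^1,x^2)$ reaches $v$ by Fact~\ref{fact:product}, and its string of gadget values is $z$. Hence the output at $v$ is valid for $z$. As $z$ was arbitrary, $\DT(S|\rho)=0$, and (i) gives $|\rho|\geq d$.
\end{proof}

\subparagraph*{Counting Dimensions.}
A free coordinate has one line cell and a fixed coordinate has two. By Claim~\ref{claim:leaf}, the final boxes of every run satisfy
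\[ \wt(U^0)+\wt(U^1)+\wt(U^2)\geq 3r+d. \]
Put $t=\lceil d/3\rceil$. In every run, some player ends with weight at least $r+t$. So there is a player $j$ for whom this happens in at least a third of the runs, and therefore in at least $N_r/3$ runs of some $j$-team.

The final boxes of player $j$ in these runs lie in $V_{r+t}$. By (ii) and Fact~\ref{fact:stable}, those that reach the same leaf are linearly independent. So each leaf receives at most $\dim V_{r+t}$ of these runs, and \eqref{eq:dim} gives
\[ \frac{N_r}{3}\leq L\cdot\dim V_{r+t}\leq L\cdot\frac87\cdot\Big(\frac8q\Big)^t\cdot N_r. \]
Thus $L\geq\frac{7}{24}(q/8)^t\geq\frac14\cdot2^{(b-3)d/3}$. The depth of the protocol is at least $\log L$, which completes the proof. \qed

\subsection{Proofs of Corollaries~\ref{cor:gip} and~\ref{cor:disc}}
In this subsection $\Sigma$ is the alphabet of $g_6$.

\begin{proof}[Proof of Corollary~\ref{cor:gip}]
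Let $t_0=|\Sigma|^2$, and index $t_0$ bits by the pairs $(x',y')\in\Sigma^2$. The identity
\[ g_6(x,y,w)=\bigoplus_{x',y'}\mathbf{1}[x=x']\cdot\mathbf{1}[y=y']\cdot g_6(x',y',w) \]
embeds $g_6$ in $\GIP_{t_0}$. By concatenating and padding with zeros, the parity of $m=\lfloor t/t_0\rfloor$ copies of $g_6$ embeds in $\GIP_t$. Theorem~\ref{thm:main} and Fact~\ref{fact:xor} give
\[ D(S\circ\GIP_t)\geq D((S\circ\oplus_m)\circ g_6)\geq m\cdot\DT(S)-2. \]
If $\DT(S)\geq1$, then also $D(S\circ\GIP_t)\geq1$. Together these give $D(S\circ\GIP_t)\geq m\cdot\DT(S)/3\geq t\cdot\DT(S)/(6t_0)$. The upper bound follows from \eqref{eq:upper} and $D(\GIP_t)\leq2t+1$. Taking $S$ to be the identity on one bit shows that $D(\GIP_t)=\Theta(t)$. With more players, the lower bound follows by fixing the additional inputs to all ones, and the upper bound is again \eqref{eq:upper}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:disc}]
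Let $M=|\Sigma|^3$ and $\varepsilon_0=2^{-M}$. We show by the usual counting argument that $g_6$ embeds in $g$. Choose $\alpha:\Sigma\to\calX$, $\beta:\Sigma\to\calY$ and $\gamma:\Sigma\to\calW$ uniformly and independently. The probability that they form an embedding is
\[ 2^{-M}\sum_{T\subseteq\Sigma^3}\E\Big[\prod_{(x,y,w)\in T}(-1)^{g_6(x,y,w)+g(\alpha(x),\beta(y),\gamma(w))}\Big]. \]
The empty set contributes $1$ to the sum. For nonempty $T$, pick $(x,y,w)\in T$ and condition on all values of the three maps except $\alpha(x),\beta(y),\gamma(w)$. Every other factor depends on at most two of these three values. So the term of $T$ is at most $\disc(g)<2^{-M}$ in absolute value. The sum is therefore positive, an embedding exists, and Theorem~\ref{thm:main} applies.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:two}}
We remove player $2$ from the gadget. With $(k,p)=s_0+s_1$, define
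\[ g'_b\big((s_0,a_0),(s_1,a_1)\big):=\begin{cases}H(\dir_p(a_0),\dir_p(a_1))&\text{if }k=2,\\ H(\dir_p(a_{1-k}),*)&\text{if }k\in\{0,1\}.\end{cases} \]
Let $d=\DT(S)$ and $r=\lfloor d/4\rfloor$, and do not pad $n$. Create one run for every pair of boxes of the following form. There are $r$ coordinates with $k=0$, there are $r$ with $k=1$, and the rest have $k=2$. In each coordinate, a player $j=k$ has a line cell, and a player $j\neq k$ has a point cell at the center $p$. Each basic box of weight $r$ belongs to player $j$ in exactly $\binom{n-r}{r}(q^2)^r(4q)^r$ runs. So we can form teams as before, and they are stable at the root.

Before the protocol starts, each run uses Fact~\ref{fact:adversary} to choose values for its $2r$ coordinates with $k\in\{0,1\}$. To fix such a coordinate to $c$, we replace the set $\{p\}$ of player $1-k$ by $R(p,(c,0))$. Then $g'_b$ equals $c$ on the two cells, and the teams remain stable by Claim~\ref{claim:ray}.

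All remaining point cells lie in coordinates with $k=2$, where both players are active. There we define ``free'' and ``fixed'' as before, omitting the passive player. The proofs of Claims~\ref{claim:simulation} and~\ref{claim:leaf} modify only the cells of the two active players in free coordinates, so they apply unchanged.

Now a fixed coordinate has one line cell and a free coordinate has none. Hence every run ends with $\wt(U^0)+\wt(U^1)\geq d$. One of the two weights is at least $d/2\geq r+d/4$, and so at least $r+t$ for $t=\lceil d/4\rceil$. For $w\geq r$, the ratio in \eqref{eq:count} is at most
\[ \frac{4n}{q(r+1)}\leq\frac{16n}{qd}\leq2^{-b/2}, \]
by the assumption on $b$. Counting as before, a protocol with $L$ leaves satisfies
\[ \frac{N_r}{2}\leq L\cdot\dim V_{r+t}\leq L\cdot2\cdot2^{-bt/2}\cdot N_r. \]
Therefore $\log L\geq bd/8-2$. \qed

\section{Concluding Remarks}
For three or more players, Theorem~\ref{thm:main} determines the deterministic complexity of every problem composed with $g_6$, up to a constant factor. Two natural questions are left open here.
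\begin{enumerate}
\item Does a constant-size gadget give a lossless theorem for two players and every $S$? By \eqref{eq:count}, the dimension count needs each player to start with lines in about $4n/q$ coordinates or more. The simulation needs two points in every coordinate that has not been queried. Three players can meet both demands. With two players we query the coordinates of the initial lines in advance, and this is why the ratio $n/\DT(S)$ appears in Theorem~\ref{thm:two}.
\item Does Theorem~\ref{thm:main} have an equally tight analogue for randomized protocols? Claim~\ref{claim:leaf} finds one input at the leaf for each consistent $z$. It says nothing about how many such inputs there are, so it does not apply to protocols that err.
\end{enumerate}

\end{document}
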